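# Stable unknotting of Arnold surfaces, and Seiberg–Witten vanishing for quotients of real Kähler surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f$ be a real ternary form of degree $2k$ with nonsingular zero curve $A\subset\mathbb{CP}^2$, and put $W=\{f\ge0\}\subset\mathbb{RP}^2$. The double plane $X_f=\{w^2=f\}$ has real points exactly when $W\neq\varnothing$. Its quotient $Y_f=X_f/\mathrm{conj}$ is the double cover of $S^4=\mathbb{CP}^2/\mathrm{conj}$ branched along the *Arnold surface*
$$\mathfrak A_f=(A/\mathrm{conj})\cup\{f\le0\}.$$
Replacing $f$ by $-f$ gives the other real structure.

A surface in $S^4$ is *standard* if it is a connected sum of unknotted tori or of standard projective planes. We write $\overline{\mathbb{RP}}^2\subset S^4$ for the standard projective plane whose double branched cover is $\overline{\mathbb{CP}}^2$.

Finashin [F2] discusses three successively weaker conjectures:

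- **Rokhlin:** $\mathfrak A_f$ is standard if $A$ has real points.
- **Finashin's BUS conjecture:** if $W\ne\varnothing$, then $Y_f$ is *blow-up stably trivial*, meaning that some blow-up of it is a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}^2$.
- **Akbulut:** the Seiberg–Witten invariants of the quotient vanish when $b^+>1$.

**Previous results.** Decomposability of the quotient was proved by Donaldson for K3 surfaces [D] and by Akbulut for maximal nests [Ak]. Finashin [F1] proved Rokhlin's conjecture for perturbations of generic real line arrangements and for some further families. The main theorem of [F2] proves the BUS conjecture when $A$ is a small perturbation of a union of two transverse nonsingular real curves, the union having real points.

For a general Kähler surface with an antiholomorphic involution, vanishing of the Seiberg–Witten invariants of the quotient was known under additional hypotheses:

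- the real locus has an orientable component of genus at least two ([F1]; see also [CJ]);
- the surface is a suitable smoothing of a "smoothly-folding" singularity [F2, Theorem 2.3.1];
- the involution is free and the surface is minimal of general type [Wa].

We prove the BUS conjecture for all double planes, at the level of Arnold surfaces and with an explicit number of blow-ups.

**Theorem A.** *Let $f$ be any real form of degree $2k$ with nonsingular zero curve and $W\neq\varnothing$. Put*
$$\nu=\tfrac32k(k-1)+1-\chi(W).$$
*Then $\nu\geq 0$, the surface $\mathfrak A_f\,\#\,\nu\overline{\mathbb{RP}}^2$ is standard, and there is a diffeomorphism*
$$Y_f\,\#\,\nu\overline{\mathbb{CP}}^2\;\cong\;\tfrac{(k-1)(k-2)}2\,\mathbb{CP}^2\;\#\;(3k^2-3k+1)\,\overline{\mathbb{CP}}^2 .$$

The number $\nu$ is the defect in Petrovsky's inequality.

We also prove Akbulut's conjecture for all Kähler surfaces with real points. In this generality it cannot come from complete decomposability, which fails even for some simply connected quotients [FS].

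**Theorem B.** *Let $\sigma$ be an antiholomorphic involution with nonempty fixed set on a compact connected Kähler surface $X$. Put $Y=X/\sigma$ and assume $b^+(Y)=p_g(X)\ge1$. For every spin$^c$ structure on $Y$ there are a smooth metric and a perturbation for which the Seiberg–Witten equations have no solution.*

*In particular, if $p_g(X)\ge2$, all Seiberg–Witten invariants of $Y$ vanish, and $Y$ has no symplectic form compatible with its orientation.*

We obtain the unstabilized Rokhlin conjecture only when $\nu=0$. A preprint of Nicou from 2000 [N] claims that conjecture in full. I know of no refereed version or confirmation of it, I have not verified it, and I do not use it. Its claim does not cover Theorem B or the local Proposition 2 below.

The proofs of the two theorems are independent. The reduction of the BUS conjecture to a problem about solitary nodes is Finashin's. The new ingredient for Theorem A is Proposition 2, which solves that problem.

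## 2. Removable peaks and the proof of Theorem A

A *flexible curve* in a conjugation-invariant open set $U\subset\mathbb{CP}^2$ consists of:

- a properly embedded, invariant, oriented smooth surface $A$ whose orientation is reversed by conjugation;
- a region $W\subset U\cap\mathbb{RP}^2$ bounded by $A\cap\mathbb{RP}^2$.

A real holomorphic function $h$ with nonsingular zero set defines the flexible curve $(\{h=0\},\{h\ge0\})$. Singular points of a function will always mean singular points of its zero curve.

A real node $p$ of $h$ has two smoothings $h\pm\varepsilon\beta$, where $\beta$ is an invariant cutoff function equal to $1$ near $p$. They are well defined up to equivariant isotopy near $p$. Call the node a *peak* if its Hessian is negative definite, and *harmless* otherwise.

A *harmless move* replaces one smoothing of $x^2+y^2$, or of $x^2-y^2$, by the other. It is performed inside a ball embedded equivariantly and preserving orientation. Flexible curves are *equivalent in $U$* if they are related by harmless moves and compactly supported equivariant isotopies in $U$.

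A peak that is the only singular point in $U$ is *removable in $U$* if its two smoothings are equivalent in $U$. Removability in a smaller set implies removability in a larger one. For a closed ball these notions refer to its interior.

**Lemma 1.** *Let $h_t$, $0\le t\le1$, be a smooth path of real polynomials with a peak at $0$, whose curves are transverse to the boundary of a ball $B$ about $0$. Suppose there are no other singular points in $B$, except that for finitely many $t\in(0,1)$ one further real node is crossed transversally. Suppose each such node is either harmless or a peak removable in a ball in $B\setminus\{0\}$.*

*Then the peak of $h_0$ is removable in $B$ if and only if the peak of $h_1$ is.*

*Proof.* Apply the parametric Morse lemma at $0$ and equivariant isotopy extension elsewhere. They show that the two nodal curves are related by equivariant orientation-preserving diffeomorphisms of $B$, holomorphic near $0$, and by equivalences supported away from $0$. The diffeomorphisms preserve the equivalence relation. The equivalences can be applied to both smoothings at $0$ and change neither equivalence class. ∎

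**Proposition 2.** *Let $f_i\to f$ be real polynomials in $x,y$ of bounded degree. Let $z\in\mathbb R^2$ be a zero of $f$ that is an isolated critical point of $f$ in $\mathbb C^2$, and let $B$ be a ball about $z$. Suppose that:*

- *the only singular point of $f_i$ in $B$ is a peak $p_i$, and $p_i\to z$;*
- *$f_i(q_i)>0$ for some real points $q_i\to z$.*

*Then $p_i$ is removable in $B$ for all large $i$.*

The proof is in §3. To deduce Theorem A we use two results of [F1].

- **(F-a)** [F1, Theorem 4.1]. A harmless move changes the Arnold surface by adding or deleting a summand $\overline{\mathbb{RP}}^2$. This is a local computation in the ball where the move takes place.
- **(F-b)** [F1, Theorem 3.1]. The Arnold surfaces of any small nonsingular real perturbation of $2k$ generic real lines are standard.

*Proof of Theorem A.* The forms of degree $2k$ that are positive somewhere make up an open set. It is connected, since each such form is joined within it by a segment to a fixed positive definite form. Join $f$ to a form $f_0$ as in (F-b) by a generic path in this set. The path meets the discriminant transversally, at curves with one real node.

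Suppose that such a form $h$ has a peak. Choose a real line at infinity transverse to its curve. As $t\to0$, the affine polynomials $t^{2k}h(x/t,y/t)$ converge to a squarefree binary form. The rescaled peak and a rescaled point where $h>0$ both tend to $0$. By Proposition 2, the peak of $h$ is removable in a ball of $\mathbb C^2$. Hence the flexible curves of $f$ and $f_0$ are equivalent in $\mathbb{CP}^2$.

Each flexible curve in this chain has a double plane $X$, a quotient $Y$, and a connected Arnold surface $\mathfrak A$. The two smoothings of a node are non-equivariantly isotopic, by rotating $\varepsilon$ in $\mathbb C$. So $X$ keeps its diffeomorphism type, and $b^-(X)=3k^2-3k+1$.

Pullback embeds $H^2(Y;\mathbb R)$ in $H^2(X;\mathbb R)$ and doubles the intersection form. Thus $b^-(Y)\le b^-(X)$ throughout the chain. By (F-a), the surface
$$\mathfrak A\;\#\;\bigl(b^-(X)-b^-(Y)\bigr)\overline{\mathbb{RP}}^2$$
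is constant along the chain. Choose the smoothing of one node of the line arrangement so that $\mathfrak A_{f_0}$ is non-orientable. By (F-b), the displayed surface is then a sum of standard projective planes. Its double cover is a sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}^2$.

Finally,
$$b^+(Y_f)=p_g=\tfrac12(k-1)(k-2),\qquad b^+(X_f)=2p_g+1,\qquad 2\chi(Y_f)=\chi(X_f)+2\chi(W).$$
These give $b^-(Y_f)=\frac32k(k-1)+\chi(W)$, so $b^-(X_f)-b^-(Y_f)=\nu$. ∎

## 3. Proof of Proposition 2

### 3.1. Two basic cases

**Lemma 3.** *Proposition 2 holds if $z$ is a double point or an ordinary triple point of $f$.*

*Proof. Double point.* The Hessian of $f$ is negative semidefinite and nonzero. By the parametric Morse lemma, $f_i=-y^2+\phi_i(x)$ in real holomorphic coordinates centred at $p_i$, on a bidisc of fixed size.

The nonzero roots of $\phi_i$ are simple, and $\phi_i$ is positive at real points tending to $0$. So its nearest nonzero real root $r$ tends to $0$; say $r>0$. Then $\phi_i=x^2(x-r)u(x)$ with $u>0$ on $[0,r]$. By the maximum principle, $u$ is bounded independently of $i$.

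Choose a thin, invariant, convex complex neighbourhood $D$ of $[0,r]$ on which $u\neq0$, and put $y=\sqrt u\,y'$. For a small fixed $\rho$, the domain $D\times\{|y'|\le\rho\}$ lies in $B$. On it,
$$f_i/u=-y'^2+x^2(x-r).$$

Consider the functions $-y'^2+c(x)$, where $c$ is a real monic cubic with all roots in the interior of $D$. For large $i$ their curves miss $\{|y'|=\rho\}$ and are transverse to the rest of the boundary. The space of these cubics is contractible, so a family of equivariant isotopies makes all the curves agree near the boundary.

The two smoothings of the peak correspond to squarefree cubics with three real roots and with one real root. Each of these two sets of cubics is connected. We can pass from the first to the second by letting the two *largest* roots collide. This produces a node with indefinite Hessian, which is harmless. So the peak is removable.

*Ordinary triple point.* The germ of $f$ is right-equivalent over $\mathbb R$ to its cubic part $C$, and adding polynomials of degree at most two gives a versal unfolding [AGV]. So in real holomorphic coordinates centred at $p_i$, on a neighbourhood of fixed size, $f_i=C+Q_i$. Here the $Q_i\to0$ are negative definite quadratic forms.

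The cubic $C+Q$ has a second singular point only if $C$ and $Q$ have a common factor. This excludes at most one ray from the three-dimensional cone of negative definite $Q$. By Lemma 1, removability is the same for all the remaining small $Q$.

Let $Q$ tend to $-\varepsilon\ell^2$, where $\ell$ is a real linear form not dividing $C$. The limit has a double point at $0$ and takes positive values arbitrarily near $0$. The first case applies. ∎

### 3.2. A minimal counterexample

Suppose that Proposition 2 is false. After passing to a subsequence, translating and rotating, we may assume that no $p_i$ is removable, that $z=p_i=0$, and that $q_i=(0,\eta_i)$ with $\eta_i\downarrow0$. Substituting $x+\kappa y(y-\eta_i)$ for $x$, with $\kappa$ a generic real number, we may also assume $f(0,y)\not\equiv0$. These changes preserve the Milnor number of the limit. Call such a counterexample *normalized*.

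Choose a normalized counterexample $f_i\to F$ for which
$$(\mu,n)=\bigl(\text{Milnor number of $F$ at }0,\ \operatorname{ord}_0F(0,y)\bigr)$$
is lexicographically minimal. Then Proposition 2 holds at all points of Milnor number less than $\mu$. By Lemma 3, $F$ has multiplicity at least three, so $n\ge3$.

Fix $N\ge2\mu+n+10$ bounding the degrees of the $f_i$. Let $\Lambda$ be the space of real polynomials of degree at most $N$ that are singular at $0$, with a Euclidean norm. Shrink $B$ to a Milnor ball of $F$. Choose a small open ball $\Lambda'\subset\Lambda$ about $F$ such that every $f\in\Lambda'$ has the following properties.

- Its curve is transverse to $\partial B$.
- The Milnor numbers of its critical points in $B$ add up to $\mu$.
- On a fixed small bidisc containing these points, it has a Weierstrass factorization $f=u_fw_f$. Here $u_f$ is a unit, positive at real points, and $\pm w_f$ is monic of degree $n$ in $y$.

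Put
$$P_f(y)=w_f(0,y)=\pm y^n+\dots+c(f)\,y^2.$$
The map $f\mapsto P_f$ is smooth. Its derivative $dP(g)$ is the remainder of $g(0,y)/u_f(0,y)$ modulo $P_f$.

Let $\mathcal K_0$ be the set of $f\in\Lambda'$ whose only singular point in $B$ is a peak at $0$ that is not removable in $B$. Let $\mathcal K$ be its closure in $\Lambda'$. Let $Z$ be the set of $f\in\Lambda'$ with the same invariants $(\mu,n)$ at $0$ as $F$. Neither invariant can increase in $\Lambda'$, so minimality gives:

$$\text{If } h_j\in\mathcal K,\quad h_j\to f\in\Lambda',\quad h_j(0,t_j)>0,\quad t_j\downarrow0,\quad\text{then } f\in Z.\tag{1}$$

We will show that $\mathcal K$ is too large for (1) to hold.

### 3.3. Directions in which $\mathcal K$ extends

Let $f\in\mathcal K$ with $c(f)<0$, that is, with $f_{yy}(0)<0$. Let $\Sigma_f$ be the set of real singular points of $f$ in $B\setminus\{0\}$. There are fewer than $\mu$ of them, and each has Milnor number less than $\mu$. Define
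$$T_f=\{g\in\Lambda:\ g|_{\Sigma_f}=0,\ \ d_0^2g(v,v)=0\text{ for all }v\in\ker d_0^2f\}.$$

**Lemma 4.** *Such an $f$ is nonpositive near $0$ in $\mathbb R^2$. If a smooth function $\Psi$ has a local minimum on $\mathcal K$ at $f$, then $d\Psi$ vanishes on $T_f$.*

*Proof.* Take $h_j\in\mathcal K_0$ tending to $f$. The origin is a double point of $f$. By Lemma 3, $h_j\le0$ on a fixed real neighbourhood of $0$ for large $j$. This proves the first claim.

A zero of $h_j$ in an open set where $h_j\le0$ is singular. So $h_j<0$ on that neighbourhood away from $0$. For the same reason, after passing to a subsequence, each $z\in\Sigma_f$ has one of two types:

- type $-$: $h_j<0$ on a fixed real neighbourhood of $z$;
- type $+$: $h_j(z_j)>0$ for some real points $z_j\to z$.

Call $g\in\Lambda$ *admissible* if each $g(z)$ is nonzero with the sign of the type of $z$, and $d_0^2g(v,v)<0$ for all nonzero $v\in\ker d_0^2f$. Admissible polynomials exist by interpolation, and adding an element of $T_f$ preserves admissibility.

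It suffices to prove that $f+tg\in\mathcal K$ for admissible $g$ and small $t\ge0$. For then $d\Psi\ge0$ on a translate of $T_f$, which forces $d\Psi(T_f)=0$.

Consider the path $h_j+sg$, $0\le s\le t$, with $t$ small and $j$ large. Its real singular points in $B$ lie near $\{0\}\cup\Sigma_f$. We examine these places in turn.

*Near $0$.* The origin stays a peak and is the only real zero. This is clear if $d_0^2f$ is nondegenerate. Otherwise, on a small fixed rectangle every $h\in\Lambda$ near $f$ is strictly concave in $y$, with maximum at $y=\gamma_h(x)$. The graph of $\gamma_h$ passes through $0$, with direction close to $\ker d_0^2f$. So $g(x,\gamma_h(x))\le-\kappa x^2$ for a uniform $\kappa>0$. Therefore
$$\max_y(h_j+sg)\le\max_yh_j-\kappa sx^2,$$
which proves the assertion.

*Near a point of type $-$.* The function stays negative, so it has no real zero.

*Near a point $z$ of type $+$.* The function stays positive at $z_j$. Fix a small ball $B_z\subset B\setminus\{0\}$ about $z$. Proposition 2 holds for $(f,z)$, so there is $\delta>0$ with the following property. If $|h-f|<\delta$, if $h$ is positive somewhere within $\delta$ of $z$, and if its only singular point in $B_z$ is a peak, then that peak is removable in $B_z$.

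These properties of the path persist under a sufficiently small perturbation in $\Lambda$ fixing $h_j$. The space $\Lambda$ realizes arbitrary real 2-jets at any two nonzero real points, and arbitrary conjugate 2-jets at any pair of conjugate points. So a generic perturbed path meets, besides the origin, only single real nodes, and crosses them transversally.

By Lemma 1 its endpoint lies in $\mathcal K_0$. Hence $h_j+tg\in\mathcal K$. Letting $j\to\infty$ gives $f+tg\in\mathcal K$. ∎

### 3.4. Controlling the directions along $Z$

Fix a small $\rho>0$. Let $C_f$ be the part of $\{w_f=0\}$ over $|x|\le\rho$, and let $\widetilde C_f$ be its normalization. Then $\widetilde C_F$ is a union of discs, each with one *centre* over $x=0$. Write $y_1^f,\dots,y_n^f$ for the roots of $w_f(x,\cdot)$, and put $y_l=y_l^F$.

For $g\in\Lambda$, let $V_g=-g/F_y$, a meromorphic function on $\widetilde C_F$. Its value $V_{g,l}$ on the sheet $y_l$ is the first variation of that root in the direction $g$. Define
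$$J=\{g\in\Lambda:\ V_g\text{ is holomorphic and zero at every centre}\},$$
and let $\pi:\Lambda\to J$ be the orthogonal projection.

**Lemma 5.** *Suppose that $h_j\in Z\setminus\{F\}$, $h_j\to F$, and $(h_j-F)/|h_j-F|\to g$. Then $g\in J$, and*
$$V_{g,l}-V_{g,m}=O(y_l-y_m)\quad\text{as }x\to0,\text{ for all }l\ne m.\tag{2}$$

*Proof.* For $h\in Z$, the discriminant of $w_h$ has order $\mu+n-1$ at $x=0$. This is Teissier's formula $(h\cdot h_y)_0=\mu+(h\cdot x)_0-1$ for intersection multiplicities [Te]. By Rouché's theorem, the discriminant has no other zero in $|x|\le\rho$ when $h$ is near $F$.

Put $x=\xi^{n!}$. The roots $y_l^h$ are then holomorphic in $\xi$, vanish at $0$, and are pairwise distinct elsewhere. By the implicit function theorem,
$$(y_l^{h_j}-y_l)/|h_j-F|\to V_{g,l}$$
uniformly on the boundary circle. By the maximum principle, the convergence holds on the whole disc. Hence $g\in J$.

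By Rouché's theorem again, $y_l^{h_j}-y_m^{h_j}$ has the same order at $0$ as $y_l-y_m$. This gives (2). ∎

The next proof uses the classical correspondence between adjoint functions and holomorphic differentials.

**Lemma 6.** *If $f\in\mathcal K$ is close enough to $F$ and $c(f)<0$, then $\pi$ maps $T_f\cap\ker dP$ onto $J$.*

*Proof.* Fix $g\in J$. It is enough to find $g_f\in T_f\cap\ker dP$ tending to $g$ as $f\to F$.

*Approximating a differential.* The form $\omega=g\,dx/(x\,\partial_yw_F)$ is holomorphic on $\widetilde C_F$. So $\omega=2\partial H$ for a real harmonic function $H$.

Given $0<s<\rho$, for $f$ close to $F$ the curves $C_f$ and $C_F$ are canonically isomorphic unramified coverings of the annulus $s\le|x|\le\rho$. Let $H_f$ be the harmonic function on $\widetilde C_f$ with the same boundary values as $H$. Over the annulus, the maximum principle gives
$$|H_f-H|\le2\max|H|\,\frac{\log(\rho/|x|)}{\log(\rho/s)}.$$
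Since $s$ is arbitrary, the holomorphic forms $\omega_f=2\partial H_f$ converge to $\omega$ over $|x|=\rho/2$.

*Extending it to the plane.* Put
$$a_f(x,y)=\sum_{l=1}^n\frac{\omega_f}{dx}(x,y_l^f)\;\frac{w_f(x,y)}{y-y_l^f}.\tag{3}$$
Traces of holomorphic 1-forms are holomorphic, so $a_f$ is holomorphic. By the maximum principle, $a_f\to a_F$ over $|x|\le\rho/2$. On $\widetilde C_f$ we have
$$a_f\,dx/\partial_yw_f=\omega_f.$$
In particular $g-xa_F$ vanishes on $C_F$, so $g=xa_F+bw_F$ with $b$ holomorphic. Set $G_f=xa_f+bw_f$. Then $G_f\to g$.

*Checking the conditions.* At a singular point of $C_f$, the form $dx/\partial_yw_f=-dy/\partial_xw_f$ has a pole on every branch. So $a_f$ vanishes there. It follows that $G_f$ vanishes on $\Sigma_f$ and is singular at $0$. Also $P_f$ divides $G_f(0,y)$.

Suppose that $0\ne v\in\ker d_0^2f$. Locally $f=-\tilde y^2+\phi(x)$, and $\phi\le0$ by Lemma 4. So $\phi$ has even order at least four. The two branches are therefore smooth, tangent to $v$, and parametrized by $x$. On them $\partial_yw_f=O(x^2)$, hence $a_f=O(x^2)$. Thus $d_0a_f(v)=0$, and so $d_0^2G_f(v,v)=0$.

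All these conditions are invariant under conjugation, so by averaging we may assume that $G_f$ is real.

*Returning to polynomials.* Let $E_f$ be the remainder of $G_f-g$ on division by the two one-variable polynomials
$$x^3\prod_{z\in\Sigma_f}(x-x(z)),\qquad yP_f(y)\prod_{z\in\Sigma_f}(y-y(z)).$$
It is a real polynomial of degree at most $2\mu+n\le N$. All roots of the two divisors tend to $0$, so Cauchy's formula for the remainder gives $E_f\to0$. The conditions checked above depend only on the class of $G_f$ modulo the two divisors. So $g_f=g+E_f$ has the required properties. ∎

**Lemma 7.** *Let $f\in\mathcal K$ satisfy $c(f)<0$ and $P_f(\eta)>0$, where $\eta>0$. Then $dc$ is nonzero on $T_f$. If $n\ge4$, the functionals $dc$ and $dP(\cdot)(\eta)$ are independent on $T_f$.*

*Proof.* Suppose that $e$ points of $\Sigma_f$ lie on the $y$-axis. They are multiple roots of $P_f$. In addition, $0$ is a double root, and some root in $(0,\eta)$ has odd multiplicity. Hence $2e\le n-3$.

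Let $S(y)$ be any real polynomial of degree at most $n-3$ vanishing at these $e$ points. Let $g_1(y)$ be the remainder of $u_f(0,y)\,y^2S(y)$ modulo $P_f$. It is divisible by $y^2$ and vanishes at the $e$ points.

The kernel of $d_0^2f$ contains no nonzero vertical vector. So by interpolation there is a real polynomial $b$ of degree at most $\mu$ with $g=g_1+x^2b\in T_f$. Then $dP(g)=y^2S$.

Since $e\le n-3$, the value $S(0)$ is arbitrary. If $n\ge4$, then $e\le n-4$, so the pair $(S(0),S(\eta))$ is arbitrary. ∎

### 3.5. The contradiction

Choose a closed ball $\Lambda_r\subset\Lambda'$ about $F$ so small that Lemma 6 holds on it and
$$|f-F|\le2|\pi(f-F)|\quad\text{for }f\in Z\cap\Lambda_r.\tag{4}$$
This is possible by Lemma 5. By (1), (4) and compactness, there is $\varepsilon>0$ such that
$$\text{no }f\in\mathcal K\cap\partial\Lambda_r\text{ has both }|\pi(f-F)|<\varepsilon\text{ and }P_f(\eta)>0\text{ for some }\eta\in(0,\varepsilon].\tag{5}$$

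Let $J_\varepsilon$ be the open $\varepsilon$-ball in $J$. Fix a term $f_i$ of the counterexample with $\eta_i<\varepsilon$ and $|f_i-F|<\min(\varepsilon,r)$. Define a map $\Pi$ and a convex open set $O$ as follows.

- If $n\ge4$, put $\Pi(f)=\bigl(\pi(f-F),\,c(f),\,P_f(\eta_i)\bigr)$ and $O=J_\varepsilon\times(-\infty,0)\times(0,\infty)$.
- If $n=3$, put $\Pi(f)=\bigl(\pi(f-F),\,c(f)\bigr)$ and $O=J_\varepsilon\times(-\varepsilon,0)$.

In the second case, $c(f_i)<0<P_{f_i}(\eta_i)$ forces the leading sign to be $+$. Thus $P_f=y^3+c(f)y^2$, and $\Pi(f)\in O$ implies $P_f(\varepsilon)>0$.

In both cases the compact set $M=\Pi(\mathcal K\cap\Lambda_r)$ meets $O$, at $\Pi(f_i)$. We claim that $O\subset M$.

If not, $O$ contains a boundary point of $M$. Choose $o\in O\setminus M$ so close to it that a nearest point $\Pi(f)$ of $M$ to $o$ lies in $O$. By (5), $f$ is interior to $\Lambda_r$. So $\Psi=|\Pi-o|^2$ has a local minimum on $\mathcal K$ at $f$. By Lemma 4, the nonzero vector $\Pi(f)-o$ is orthogonal to $d\Pi(T_f)$. But $d\Pi(T_f)$ is the whole target space, by Lemmas 6 and 7. This proves the claim.

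**If $n\ge4$,** the set $O$ is unbounded, which contradicts the compactness of $M$.

**If $n=3$,** then $M$ contains $J_\varepsilon\times\{0\}$, since it is closed. So for $g\in J$ and small $t>0$ there is $h_t\in\mathcal K\cap\Lambda_r$ with $\pi(h_t-F)=tg$ and $P_{h_t}=y^3$. By (1), $h_t\in Z$. By (4) and Lemma 5, $h_t=F+tg+o(t)$. Hence (2) holds for every $g\in J$, and so for every $g\in J\otimes\mathbb C$.

Here $F$ has a triple point, which is not ordinary by Lemma 3. So $y_l-y_m=o(x)$ for some $l\ne m$. Choose a holomorphic function $V$ on $\widetilde C_F$, zero at the centres, such that $V_l-V_m$ is not $o(x)$:

- if the two sheets lie on different branches, take $V=x$ on one of them and $V=0$ elsewhere;
- if they lie on one branch, with $x=\xi^e$, take $V=\xi$ on it and $V=0$ elsewhere.

Apply (3) to the holomorphic form $-V\,dx/x$ on $\widetilde C_F$. Let $g$ be the Taylor polynomial of degree $N$ of the resulting function $u_Fxa_F$. On $C_F$ we have $y=O(x)$ and $|F_y|\ge\mathrm{const}\cdot|x|^{\mu+2}$. Hence $V_g=V+O(x^2)$. So $g$ lies in $J\otimes\mathbb C$ and violates (2).

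This contradiction proves Proposition 2, and with it Theorem A. ∎

## 4. Proof of Theorem B

We use Witten's perturbation by a holomorphic 2-form [Wi], on smooth metrics converging to the singular quotient metric. (For Seiberg–Witten theory with cone metrics in another setting, see [L].) The Kähler identities force a limiting spinor to be bounded away from zero near some real point. The holonomy around the real locus forbids this. We follow the conventions of [M].

Let $R$ be the fixed surface and $g$ a $\sigma$-invariant Kähler metric. We also regard $g$ as a metric on $Y\setminus R$. Let $r$ be the distance to $R$. Constants $C$ below do not depend on $\varepsilon$.

### Step 1. Metrics

*There are smooth metrics $g_\varepsilon$ on $Y$ that equal $g$ on $\{r\ge2\varepsilon\}$, are uniformly equivalent to a fixed smooth metric $\hat g$, and have scalar curvature at least $-C$.*

Identify a tube about $R$ in $X$ with a normal disc bundle by the exponential map. Then $\sigma$ acts by $-1$ on the fibres. Put
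$$g'=g_R+dr^2+r^2\vartheta^2,$$
where $\vartheta$ is the angular form of the normal connection, defined up to sign.

Since $R$ is totally geodesic, the smooth tensor $g-g'$ is $O(r^2)$. Interpolating from $g'$ to $g$ on $\varepsilon\le r\le2\varepsilon$, with a cutoff function of $r/\varepsilon$, therefore gives invariant metrics that are bounded in $C^2$.

The quotient tube is a disc bundle with radius $r$ and angular form $2\vartheta$. On $\{r\le\varepsilon\}$, replace $dr^2$ by $h^2dr^2$. Here $h(r)$ is smooth and nondecreasing, equals $\frac12$ near $0$, and equals $1$ near $\varepsilon$. Near $R$ the new metric is
$$g_R+\tfrac14\bigl(dr^2+r^2(2\vartheta)^2\bigr),$$
which is smooth on $Y$.

The fibres are totally geodesic, with Gauss curvature $K=h'/(rh^3)\ge0$. By O'Neill's formula, the scalar curvature on $\{r\le\varepsilon\}$ is $s_R+2K+O(r^2)$, where $s_R$ is that of $g_R$. It is therefore bounded below. Uniform equivalence follows from $\frac12\le h\le1$.

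### Step 2. A limiting solution

Fix a spin$^c$ structure on $Y$ and a smooth unitary connection $A_0$ on its determinant line. Since $p_g\ge1$, there is a nonzero holomorphic 2-form $\Omega$ with $\sigma^*\Omega=\overline\Omega$. The form $\eta=\operatorname{Re}\Omega$ descends to a bounded self-dual form on $Y\setminus R$.

Put $\theta=-i\eta^{0,2}$, so that $\bar\theta$ is a nonzero constant multiple of $\Omega$. Replacing $\Omega$ by $-\Omega$ if necessary, we may assume
$$\operatorname{Re}\int_{X\setminus R}F_{A_0}\wedge\bar\theta\ \ge0.\tag{6}$$

Let $\lambda_\varepsilon$ be a cutoff function equal to $0$ for $r\le2\varepsilon$ and to $1$ for $r\ge3\varepsilon$. Suppose, for a contradiction, that for every small $\varepsilon$ the equations
$$D_A\Phi=0,\qquad F_A^+=q(\Phi)+i\lambda_\varepsilon\eta$$
have a solution $(A_\varepsilon,\Phi_\varepsilon)$ for the metric $g_\varepsilon$.

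The Weitzenböck formula, the lower bound on scalar curvature and the maximum principle give $|\Phi_\varepsilon|\le C$. Hence $|F^+_{A_\varepsilon}|\le C$. Integrating the same formula gives $\|\nabla_{A_\varepsilon}\Phi_\varepsilon\|_{L^2}\le C$. The Chern–Weil identity $\|F\|^2=2\|F^+\|^2-4\pi^2c_1^2$ gives $\|F_{A_\varepsilon}\|_{L^2}\le C$.

Choose the gauge so that $a_\varepsilon=A_\varepsilon-A_0$ is $\hat g$-coclosed with bounded harmonic part. Then $a_\varepsilon$ is bounded in $W^{1,2}(Y,\hat g)$. On a compact subset of $Y\setminus R$ the equations are eventually independent of $\varepsilon$, and together with the gauge condition they are elliptic.

By the usual bootstrapping, a subsequence converges smoothly on compact subsets of $Y\setminus R$. The limit $(A=A_0+a,\Phi)$ solves the equations for the metric $g$ and the perturbation $\eta$, and
$$\Phi\in L^\infty,\qquad a,\ F_A,\ \nabla_A\Phi\in L^2.\tag{7}$$

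### Step 3. A lower bound for $|\Phi|$

Pull the solution back to the Kähler manifold $X\setminus R$. There $\Phi=(\alpha,\beta)\in\Omega^0(E)\oplus\Omega^{0,2}(E)$ for a Hermitian line bundle $E$, and
$$\bar\partial_A\alpha+\bar\partial_A^*\beta=0,\qquad F_A^{0,2}=\tfrac12\bar\alpha\beta-\theta,\qquad \bar\partial_A^2\alpha=\tfrac12F_A^{0,2}\alpha.$$

Since $R$ has codimension two, there are logarithmic cutoff functions $0\le\zeta_j\le1$, compactly supported in $X\setminus R$, with $\zeta_j\to1$ pointwise and $\|d\zeta_j\|_{L^2}\to0$.

Apply $\bar\partial_A$ to the first equation, pair with $\zeta_j\beta$, and integrate by parts. By (7), the term containing $d\zeta_j$ tends to zero. We obtain
$$\langle F_A^{0,2},\tfrac12\bar\alpha\beta\rangle_{L^2}+\|\bar\partial_A^*\beta\|^2=0.$$
By the second equation, this says
$$\|F_A^{0,2}\|^2+\|\bar\partial_A^*\beta\|^2+\int F_A\wedge\bar\theta=0.$$

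Because $a\in L^2$ and $d\bar\theta=0$, the same cutoffs show that $\int da\wedge\bar\theta=0$. So the last integral is the one in (6), and its real part is nonnegative. Therefore $F_A^{0,2}=0$ and $\bar\alpha\beta=2\theta$. In particular,
$$|\Phi|^2\ge c\,|\Omega|\quad\text{for some }c>0.\tag{8}$$

### Step 4. A Hardy inequality

This step is the familiar Aharonov–Bohm mechanism. Let $\gamma\subset Y\setminus R$ be a normal circle of radius $r$ about a point of $R$. It lifts to a half-circle in $X$ whose endpoints are exchanged by $\sigma$.

As $r\to0$, the Levi-Civita holonomy of $g$ along $\gamma$ therefore tends to $d\sigma=\operatorname{diag}(1,1,-1,-1)$, uniformly along $R$. The holonomy of $A_0$ tends to $1$, since $A_0$ is smooth on $Y$.

So the holonomy of the spinor connection $\nabla_{A_0}$ approaches Clifford multiplication by $\pm e_3e_4$, where $e_3,e_4$ is an orthonormal normal frame. Its eigenvalues approach $\pm i$ and stay a fixed distance from $1$. Fourier expansion along $\gamma$ gives, for small $r$,
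$$\int_\gamma|\Phi|^2\le Cr^2\int_\gamma|\nabla_{A_0}\Phi|^2.$$

By (7), $\nabla_{A_0}\Phi=\nabla_A\Phi-\frac12a\otimes\Phi$ lies in $L^2$. Integrating over all the circles in a tube about $R$ gives
$$\int r^{-2}|\Phi|^2<\infty.\tag{9}$$

The surface $R$ is nonempty and totally real, so the nonzero holomorphic form $\Omega$ cannot vanish at every point of $R$. Near a point of $R$ where $\Omega\ne0$, (8) bounds $|\Phi|$ below. The integral in (9) is then at least a positive multiple of $\int_0 dr/r=\infty$, a contradiction.

Hence for some $\varepsilon$ the equations have no solution. When $b^+(Y)\ge2$, the Seiberg–Witten invariants do not depend on the metric or the perturbation, so they all vanish. A closed symplectic 4-manifold with $b^+\ge2$ has a nonzero Seiberg–Witten invariant [Ta], which gives the last assertion. ∎
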